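\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\Int}{\mathrm{Int\,}}
\newcommand{\Ker}{\mathrm{Ker\,}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\st}{\mathrm{st}}

\begin{document}

\title[Convexity and the characteristic foliation]{Contact convexity by a $C^0$-small change of the characteristic foliation}
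\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 57R17; Secondary: 37C10, 53C17}

\begin{abstract}
We show that any closed co-oriented hypersurface in a contact manifold can be made convex by a perturbation which is bounded in $C^1$ and is $C^1$-small along the contact planes. In particular, its characteristic foliation changes by a $C^0$-small amount. In the Folland--Stein H\"older scale the approximation holds for all exponents $r<2$, and this range is optimal.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\xi=\Ker\alpha)$ be a contact manifold of dimension $2n+1\geq5$. Hypersurfaces in $M$ are assumed closed and co-oriented. A hypersurface is {\em convex} when some contact vector field is transverse to it. The stronger notion of Weinstein convexity is recalled in Section~\ref{sec:conv}. Our starting point is the following result.

\begin{theorem}[Honda and Huang, \cite{HH}]\label{thm:HH}
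Every hypersurface $\Sigma\subset M$ can be moved to a Weinstein convex one by a $C^0$-small isotopy.
\end{theorem}

A simpler proof was given by Eliashberg and Pancholi \cite{EP}. In dimension $3$ a $C^\infty$-small isotopy suffices for convexity, by a theorem of Giroux \cite{Gi}. In higher dimensions Chaidez \cite{Ch} found hypersurfaces with no convex $C^2$-approximation, and he conjectured that $C^1$-approximation is always possible. Both proofs of Theorem~\ref{thm:HH} insert singular points all over $\Sigma$, and so destroy its characteristic foliation. We show that the foliation can be kept almost intact, and that Chaidez's conjecture holds when derivatives are taken along $\xi$.

Fix a Riemannian metric and finitely many vector fields $Y_i$ spanning $\xi$ near $\Sigma$. For an integer $r$, the norm $\|G\|_{C^r_\xi}$ is the maximum of the $C^0$-norms of the functions $Y_{i_1}\cdots Y_{i_j}G$, $0\leq j\leq r$. For fractional $r$ one adds the H\"older seminorms of the top derivatives with respect to the Carnot--Carath\'eodory distance, see \cite{FS}. The $C^1_\xi$-norm of $G$ is equivalent to the $C^0$-norm of the contact vector field with Hamiltonian $G$. The $C^2_\xi$-norm dominates the usual $C^1$-norm.

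\begin{theorem}\label{thm:main}
Let $\Sigma=\{F=0\}$ be a hypersurface, given as a regular level of a smooth function. There is a constant $C$ such that for every $\eps>0$ one can find a smooth function $\wt F$, equal to $F$ outside the $\eps$-neighborhood of $\Sigma$ and having a regular level $\wt\Sigma=\{\wt F=0\}$, with the following properties:
\begin{itemize}
\item[a)] $\|\wt F-F\|_{C^1_\xi}<\eps$ and $\|\wt F-F\|_{C^2_\xi}\leq C$;
\item[b)] $\wt\Sigma$ is convex, and is joined to a Weinstein convex hypersurface by an $\eps$-small isotopy through convex hypersurfaces;
\item[c)] $\wt\Sigma=e_1(\Sigma)$ for an $\eps$-small isotopy $e_s:\Sigma\to M$ of the inclusion with $|de_s|\leq C$;
\item[d)] if all singular points of $\Sigma$ are hyperbolic, then $e_s$ is fixed near them and creates no new ones.
\end{itemize}
\end{theorem}

Here isotopies are small in the $C^0$-sense. The contact vector fields of $F$ and $\wt F$ span the characteristic foliations of $\Sigma$ and $\wt\Sigma$, so by a) these foliations are $C^0$-close. For the same reason $\wt\Sigma$ itself cannot in general be Weinstein convex: if $\Sigma$ has no singular points, then neither has $\wt\Sigma$.

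Interpolating the two bounds in a), we see that {\em convex hypersurfaces are $C^r_\xi$-dense for every $r<2$}. At $r=2$ boundedness cannot be improved to smallness:

\begin{prop}\label{prop:sharp}
For every $n\geq2$ there is a hypersurface in a contact manifold of dimension $2n+1$ such that no $C^1$-close, and hence no $C^2_\xi$-close, hypersurface is convex.
\end{prop}

Our proof does not use Theorem~\ref{thm:HH}, but it owes much to its proofs. Blocking a flow by plugs with a small holonomy is the strategy of \cite{HH,EP}, and goes back to Wilson \cite{Wi}. Packing rescaled copies of one plug is taken from \cite[Section 5]{EP}. The plug itself is different. It is built from a flat model of the Donaldson--Giroux--Mohsen open books \cite{Do,Gi02}, together with Giroux's creation of singular points \cite{Gi}. The use of a gradient flow with short trajectories recalls the $C^0$-density of Smale diffeomorphisms \cite{SS}, whose relevance to convexity was suggested in \cite{Ch}. Constants independent of $\eps$ come from the Lov\'asz local lemma \cite{EL}.

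\section{Contact convexity}\label{sec:conv}

\subsection{Characteristic foliation}
Let $\beta$ be a positive multiple of $\alpha|_\Sigma$, and $\Omega$ a positive volume form on $\Sigma$. Define a vector field $X$ and a function $g$ by
$$\iota(X)\Omega=n\beta\wedge(d\beta)^{n-1},\qquad (d\beta)^n=g\Omega .$$
Then $X$ directs the characteristic foliation, $\beta(X)=0$ and $\iota(X)d\beta=g\beta$. Hence the flow of $X$ satisfies $(X^t)^*\beta=J(t,\cdot)^{-1}\beta$, where
$$J(t,p):=\exp\Big(-\int_0^t g(X^s(p))\,ds\Big).$$
A different choice of $\Omega$ only reparametrizes the time.

The zeroes of $X$ are the singular points of $\Sigma$. At a zero $g\neq0$, and the zero is called positive or negative according to the sign of $g$. It is {\em hyperbolic} if all eigenvalues of the linearization have non-zero real part. The stable manifold of a positive hyperbolic zero and the unstable manifold of a negative one are isotropic, and so have dimension $\leq n$, see \cite[Proposition 11.9]{CE}.

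A {\em retrograde connection} is a trajectory going from a negative zero to a positive one. A {\em broken trajectory} is a finite chain of trajectory arcs in which consecutive arcs converge, in forward and backward time respectively, to a common zero. A set has {\em dimension $\leq k$} if it is covered by countably many submanifolds of dimension $\leq k$.

\subsection{Criteria for convexity}
The hypersurface $\Sigma$ is convex if and only if there is a function $f:\Sigma\to\R$ with
\begin{equation}\label{eq:convex}
gf-Xf>0,
\end{equation}
see \cite{Gi} and \cite[Lemma 3.9 and the proof of Lemma 3.10]{EP}. We will produce $f$ by an averaging argument familiar from hyperbolic dynamics, compare \cite{Le}.

\begin{lemma}\label{lm:criterion}
If for every $p\in\Sigma$ there is $t\in\R$ with $J(t,p)>2$, then $\Sigma$ is convex. If for some $p$ we have $J(t,p)\to0$ both as $t\to+\infty$ and as $t\to-\infty$, then $\Sigma$ is not convex.
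\end{lemma}

\begin{proof}
For any $f$, the $t$-derivative of $J(t,p)f(X^t(p))$ equals $-J(t,p)\,(gf-Xf)(X^t(p))$. This gives the second claim, because a strictly decreasing function cannot tend to $0$ at both ends.

For the first claim put $f_s(p):=\int_{-s}^0J(t,p)\,dt-\int_0^sJ(t,p)\,dt$ and $f:=\int_0^Tf_s\,ds$. The identity $J(t+u,p)=J(t,X^u(p))J(u,p)$ gives $gf_s-Xf_s=J(s,\cdot)+J(-s,\cdot)-2$, so
$$gf-Xf=\int_{-T}^TJ(t,\cdot)\,dt-2T.$$
By compactness, the times in the hypothesis can be bounded by some $T_0$. Iterating, we find for all $p$ and $k$ a time $|t|\leq kT_0$ with $J(t,p)>2^k$. Since $g$ is bounded, for $T=kT_0+1$ the integral is at least $c2^k$, with $c>0$ independent of $p$ and $k$. Thus \eqref{eq:convex} holds for large $k$.
\end{proof}

In particular, a convex hypersurface has no retrograde connections. Following \cite{EP}, we call $\Sigma$ {\em Weinstein convex} if $X$ has a Lyapunov function with a regular level separating the positive zeroes from the negative ones.

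\begin{lemma}[{\cite[Lemma 2.1 and Corollary 3.4]{EP}}]\label{lm:Weinstein}
Suppose that the zeroes of $X$ are hyperbolic, every trajectory converges to zeroes in both directions, and there are neither closed broken trajectories nor retrograde connections. Then $\Sigma$ is Weinstein convex.
\end{lemma}

\section{Construction of plugs}\label{sec:plugs}

\subsection{Main proposition}
Let $\HH^k=\C^k\times\R$ be the Heisenberg group, with coordinates $w_j=x_j+iy_j$ and $z$, and with the product
$$(w,z)(w',z')=\big(w+w',\,z+z'-\tfrac12\,\mathrm{Im}\textstyle\sum\bar w_jw'_j\big).$$
The contact form $\alpha_\st=dz+\lambda_\st$, where $\lambda_\st=\frac12\sum(x_jdy_j-y_jdx_j)$, is left invariant. So are the fields $E_j=\p_{x_j}+\frac{y_j}2\p_z$ and $E_j'=\p_{y_j}-\frac{x_j}2\p_z$, which span its kernel.

Put $\HH:=\HH^{n-1}$. We write $d$ for its Carnot--Carath\'eodory distance, $B_r(v)$ for closed balls, and $B_r:=B_r(0)$. The dilation $\Delta_r(w,z)=(rw,r^2z)$ multiplies $d$ by $r$ and $\alpha_\st$ by $r^2$.

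We endow $\HH\times\R^2$, with coordinates $(v,t,x)$, with the contact form $\alpha_\st-x\,dt$. The characteristic foliation of a graph $\{x=H(v,t)\}$ is directed by $\p_t+V_H$, where $V_H$ is the contact vector field on $\HH$ with Hamiltonian $H(\cdot,t)$. In particular, a graph has no singular points.

We will consider families of hypersurfaces depending on a parameter $\tau$. The word {\em path} will mean an arc of a trajectory when $\tau=0$, and an arc of a possibly broken trajectory when $\tau<0$.

\begin{prop}\label{prop:plug}
For any $\sigma\in(0,1)$ there are $\tau_1>0$ and a smooth family of $t$-preserving embeddings $\pi_\tau:\HH\times[0,1]\to\HH\times[0,1]\times\R$, $|\tau|\leq\tau_1$, with the following properties. They send $Q:=B_2\times[0,1]$ into $Q\times\R$, agree with the inclusion of $\{x=0\}$ outside a compact subset of $\Int Q$, and
\begin{itemize}
\item[P1.] for $\tau>0$ the image of $\pi_\tau$ is the graph of a smooth function $H_\tau(v,t)$.
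\end{itemize}
For $\tau\leq0$ the characteristic foliation, directed by $\p_t$ near $\p Q$, satisfies:
\begin{itemize}
\item[P2.] in each time direction, every trajectory either reaches $\{t=0\}\cup\{t=1\}$ or converges to a zero; there are no retrograde connections; if $\tau<0$, the zeroes are hyperbolic and there are no closed broken trajectories;
\item[P3.] if a path runs from $(v,0)$ to $(v',1)$, then $d(v,v')\leq\sigma$ and $v,v'\notin B_1$;
\item[P4.] there are sets $\Lambda_\pm\subset\HH$ of dimension $\leq n-1$ such that a trajectory ending at a positive zero can enter only through $\Lambda_+\times0$, and a trajectory starting at a negative zero can exit only through $\Lambda_-\times1$.
\end{itemize}
\end{prop}

\subsection{Plan of the proof}
In Section~\ref{sec:theta} we construct a periodic contact gradient flow on $\HH$. Its trajectories have bounded length, and it has a repeller $L_+$ and an attractor $L_-$ of dimension $\leq n-1$. In Section~\ref{sec:prelim} we build a preliminary plug which absorbs a thin neighborhood of a compact part of $L_-$. A time-reversed copy emits a neighborhood of a part of $L_+$. In Section~\ref{sec:assembly} we put the gradient flow between the two, so that every trajectory which is not emitted gets absorbed. A dilation then makes all displacements small.

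\subsection{A contact flow with short trajectories}\label{sec:theta}

\begin{lemma}\label{lm:theta}
There is a function $\Theta=f+ih:\HH\to\C$, invariant under a cocompact lattice, such that
\begin{equation}\label{eq:CR}
\p_z\Theta=i\Theta,\qquad E_j'\Theta=iE_j\Theta,
\end{equation}
and $f$ is a Morse function for which $0$ is a regular value.
\end{lemma}

\begin{proof}
The functions $e^{iz-|w|^2/4}A(w)$, with $A$ complex affine, solve \eqref{eq:CR}, and so do their left translates. For an integer $l$ consider the lattice $\Gamma=2l\sqrt\pi\,\Z[i]^{n-1}\times2\pi\Z$. Given $v\in\HH$, translate such a function to be centered at $v$, and sum over $\Gamma/2\pi\Z$. For large $l$ the other terms of the sum contribute arbitrarily little to the $1$-jet at $v$. Hence $(\Theta,E_1\Theta,\dots,E_{n-1}\Theta)(v)\in\C^n$ takes all values on $\Gamma$-invariant solutions. By \eqref{eq:CR} this says that the $1$-jet of $f=\mathrm{Re}\,\Theta$ at $v$ is arbitrary. Since $\Gamma\backslash\HH$ is compact, a finite-dimensional space of solutions has this property at all points. By Sard's theorem its generic element is as required.
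\end{proof}

Give $\HH$ the Riemannian metric with orthonormal frame $E_j,E'_j,\p_z$. By \eqref{eq:CR}, the contact vector field $V$ with Hamiltonian $h$ satisfies
$$V=h\p_z+\sum\big((E_jh)E_j'-(E_j'h)E_j\big)=-\nabla f,$$
$$\iota(V)d\alpha_\st=f\alpha_\st-dh,\qquad Vh=fh.$$
Broken gradient lines of a Morse function on the closed manifold $\Gamma\backslash\HH$ have bounded length. Hence the $d$-diameters of all broken trajectories of $V$ are bounded by a constant $D$.

The hypersurfaces $P_\pm:=\{h=0,\ \pm f>0\}$ are $V$-invariant and transverse to $\p_z$, and they contain all the critical points of $f$. So $\lambda:=\alpha_\st|_{P_\pm}$ is a Liouville form. Its Liouville field is $Z=V/f=\nabla\varphi$, where $\varphi:=-\log|f|$, and the zeroes of $Z$ are hyperbolic.

Let $L_+$ be the set of points whose forward $V$-trajectory stays in $\{f\geq0\}$, and $L_-$ the set of points whose backward trajectory stays in $\{f\leq0\}$. These half-trajectories converge to critical points with $f>0$ and $f<0$, respectively. The equation $Vh=fh$ then forces $h=0$ along them. Thus $L_\pm$ is the union of the stable manifolds of $Z$ in $P_\pm$, and has dimension $\leq n-1$.

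\begin{lemma}\label{lm:truncate}
For all large $R$ there are compact Weinstein domains $W_\pm\subset(P_\pm,\lambda)$, contained in $B_{1.4R}$, whose skeleta $S_\pm$ satisfy $L_\pm\cap B_{1.2R}\subset S_\pm\subset L_\pm$.
\end{lemma}

\begin{proof}
Let $c$ exceed the critical values of $\varphi$. Surround the critical points by disjoint balls of a fixed small radius. Outside these balls $|\nabla\varphi|$ is bounded away from $0$. Take $\psi:\HH\to[0,\infty)$ which vanishes on $B_{1.3R}$, exceeds $c+1-\min\varphi$ outside $B_{1.4R}$, is constant on each ball, and satisfies $|\nabla\psi|=O(1/R)$. Such a function is obtained by dilating a fixed one and flattening it on the balls. For large $R$ the function $\varphi+\psi$ is Lyapunov for $Z$. Put $W_\pm:=P_\pm\cap\{\varphi+\psi\leq c'\}$ for a regular value $c'\in(c,c+1)$. If $R\geq10D$, then the forward $Z$-trajectory of a point of $L_\pm\cap B_{1.2R}$ lies in $\{\psi=0,\ \varphi<c\}$, and hence in $W_\pm$.
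\end{proof}

\subsection{Preliminary plug}\label{sec:prelim}
Let $(W,S)$ be one of the pairs $(W_\pm,S_\pm)$.

\begin{lemma}\label{lm:prelim}
For some $T,\tau_1>0$ there is a smooth family of $t$-preserving embeddings $\HH\times[0,T]\to\HH\times[0,T]\times\R$, $|\tau|\leq\tau_1$, which modify $\{x=0\}$ only over a compact subset of $B_{1.5R}\times(0,T)$, satisfy {\rm P1} and {\rm P2} on the interval $[0,T]$, and have only negative zeroes. Moreover, there is an open neighborhood $U\subset\HH$ of $S$ such that for all $\tau\leq0$:
\begin{itemize}
\item[(i)] if a path runs from $(v,0)$ to $(v',T)$, then $v\notin U$ and $d(v,v')\leq3D+1$;
\item[(ii)] a trajectory starting at a zero can exit only through $S\times T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $a:W\to[0,1]$ be equal to $e^s$ on $Z^s(\p W)$, $s\leq0$, and to $0$ on $S$. On $W\setminus S=\p W\times(0,1]$ we have $\lambda=a\gamma$ and $Z=a\p_a$, where $\gamma=\lambda|_{\p W}$. Let $\cR$ be the Reeb field of $\gamma$. For small $\kappa>0$ the flow of $\p_z$ embeds $W\times[-2\kappa,2\kappa]$ into $\HH$. In this proof $z$ denotes the flow time, so that $\alpha_\st=dz+\lambda$.

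Take $T$ large, put $I=[1,T-1]$, and choose smooth functions as follows:
\begin{itemize}
\item[-] $\chi:[0,1]\to[0,1]$ equals $1$ on $[0,\frac12]$ and vanishes near $1$;
\item[-] $\nu:[0,T]\to[0,1]$ equals $1$ on $I$ and vanishes near $0$ and $T$;
\item[-] $b:I\to[0,1]$ vanishes near $\p I$, satisfies $|b'|\leq\frac14$, and equals $1$ at a single point $t_0$, where $b''<0$;
\item[-] $\mu(z)=\kappa\mu_1(z/\kappa)$, where $\mu_1$ is supported in $(-2,2)$, $\mu_1(z)=z$ on $[-1,1]$, $\mu_1'\leq1$ and $0\leq\mu_1(z)/z\leq1$.
\end{itemize}

\noindent{\sl The hypersurfaces.} Start with the graph of $H=-\nu(t)\chi(a)\mu(z)$. Its characteristic foliation is directed by
\begin{equation}\label{eq:outer}
\p_t+(H-aH_a)\p_z+H_zZ+H_a\cR .
\end{equation}
The graph contains the piece $\{z=-x\}$ parametrized by $\cN:=\{a\leq\frac12,\ |x|\leq\kappa,\ t\in I\}$. Replace this piece by $\{z=-\phi\}$, where
$$\phi:=x-\tfrac12(1-\tau)\,b(t)\,\chi(2a)\,\mu(2x).$$
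We have $\phi=x$ near $\p\cN$, and $|\phi|\leq|x|$ for $|\tau|\leq1$. So we get a smooth family of embedded hypersurfaces. For $\tau>0$ we have $\phi_x\geq\tau$, which gives P1.

On $\cN$ the induced form is $\beta=\lambda-x\,dt-d\phi$. The field
\begin{equation}\label{eq:inner}
X=\phi_x\p_t-(x+\phi_t)\p_x-Z-\phi_a\cR
\end{equation}
satisfies $\iota(X)d\beta=-\beta$ and agrees with \eqref{eq:outer} near $\p\cN$. Hence it directs the foliation, and all zeroes are negative.

\smallskip\noindent{\sl The dynamics.} Let $\tau\leq0$. In $\cN$ we have $\dot a=-a$ and $x\dot x\leq-x^2/2$, and outside $\cN$ we have $\dot t=1$. So a trajectory can leave $\cN$ only through $\{t=T-1\}$, and it spends time at most $T$ outside $\cN$. On $\cN_0:=\cN\cap\{a<\frac14,\ |x|<\frac\kappa2\}$ the field is
\begin{equation}\label{eq:product}
X=\big(1-(1-\tau)b(t)\big)\p_t-\big(1-(1-\tau)b'(t)\big)x\p_x-Z .
\end{equation}
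A forward half-trajectory contained in $\cN$ enters $\cN_0$. A backward one contained in $\cN$ lies in $\{a=x=0\}$. By \eqref{eq:product}, both converge to zeroes. It also follows that every trajectory starting at a zero lies in $S\times\{z=x=0\}\times[0,T]$, which proves (ii).

On this last set the $W$-component moves in the direction of $-Z$, and $t$ obeys an autonomous equation. For small $\tau<0$ that equation has two simple rest points. So the zeroes are hyperbolic and there are no closed broken trajectories. This proves P2.

No path can leave $\cN_0\cap\{t<t_0\}$ in forward time, because in $\cN_0$ we have $\dot t=\tau\leq0$ at $t=t_0$. The trajectories entering through $S\times0$ reach this region at $t=1$. So do those entering through a neighborhood $U$ of $S$, which does not depend on $\tau$.

It remains to bound the displacement. The functions $H_a$ and $\phi_a$ are $O(\kappa)$. Moreover, $\phi_a\neq0$ only if $\frac14\leq a\leq\frac12$, and a trajectory spends time at most $\log2$ in this part of $\cN$. So along a trajectory with $a>0$ the projection to $\p W$ moves by $O(\kappa)$. Each point of $W\setminus S$ is within distance $D$ of its projection. Along a trajectory with $a=0$ the $W$-component stays on one trajectory of $Z$. After the first break of a path, the $W$-component follows a broken trajectory of $-Z$. Finally, $|z|\leq2\kappa$. Altogether $d(v,v')\leq3D+1$ if $\kappa$ is small.
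\end{proof}

\subsection{From preliminary plugs to a plug}\label{sec:assembly}

\begin{proof}[Proof of Proposition \ref{prop:plug}]
Take $R\geq10(8D+2)/\sigma$ as in Lemma~\ref{lm:truncate}, and let $U_\pm\supset S_\pm$ be given by Lemma~\ref{lm:prelim}. The compact set $K:=B_{1.1R}\setminus U_+$ misses $L_+$. So $V^s(K)\subset\{f<0\}$ for all large $s$. If $v_j\in K$ and $s_j\to\infty$, then any limit point of $V^{s_j}(v_j)$ has its whole backward trajectory in $\{f\leq0\}$. It therefore lies in $L_-\cap B_{1.2R}\subset S_-$. Hence $V^s(K)\subset U_-$ for some $s>0$.

Let $\wt h$ be equal to $h$ on $B_{1.9R}$ and supported in $\Int B_{2R}$, and let $G$ be the time $s$ map of its contact flow. Both $G$ and $G^{-1}$ are holonomies of graphs of the form $\{x=\nu_1(t)\wt h(v)\}$, with $\nu_1$ compactly supported. Place the following four hypersurfaces over consecutive $t$-intervals:
\begin{enumerate}
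\item the preliminary plug for $W_+$, reflected by the strict contactomorphism $(t,x)\mapsto(T-t,-x)$;
\item the graph with holonomy $G$;
\item the preliminary plug for $W_-$;
\item the graph with holonomy $G^{-1}$.
\end{enumerate}
We orient the first one so that its foliation is again directed by $\p_t$ near the boundary. This reverses the trajectories and makes the zeroes positive. Properties P1 and P2 follow, since all positive zeroes precede all negative ones. Property P4 holds with $\Lambda_+=S_+$ and $\Lambda_-=G^{-1}(S_-)$.

Consider a path crossing all four pieces from $v$ to $v'$, and let $v_1$ be its position after the first piece. Then $v_1\notin U_+$, $G(v_1)\notin U_-$ and $d(v,v_1)\leq3D+1$. If $G(v_1)\notin B_{1.5R}$, then $v'=v_1$. Otherwise the second and fourth pieces move the point along trajectories of $V$, and $d(v_1,v')\leq5D+1$. In both cases $d(v,v')\leq8D+2\leq\sigma R/10$. If $v$ or $v'$ were in $B_R$, we would have $v_1\in K$, and hence $G(v_1)\in U_-$, a contradiction.

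To finish, apply the contactomorphism $(v,t,x)\mapsto(\Delta_{1/R}v,\,t/T',\,T'x/R^2)$, where $T'$ is the total length of the four intervals.
\end{proof}

\section{Blocking collections}\label{sec:blocking}

We now install copies of the plug in long thin flow-boxes of width comparable to a small number $\delta$. All estimates have to be independent of $\delta$, including near the singular points.

\subsection{Uniform families}
Normalize the metric so that $|\alpha|\leq1$. For $p$ in a compact neighborhood of $\Sigma$ fix Darboux charts $\Phi_p$, defined on a common neighborhood of $0\in\HH^n$, with $\Phi_p(0)=p$ and $\Phi_p^*\alpha=\alpha_\st$. Using a finite atlas and left translations, we make them and their inverses bounded in $C^\infty$.

On a hypersurface $\Sigma'=\{F'=0\}$ let $\rho(p)$ be the norm of $\alpha|_{T_p\Sigma'}$. If $F'$ is $C^1$-close to $F$, then $\rho$ is comparable to the norm of $dF'|_\xi$.

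\begin{definition}
A family of functions $F'$, which are $C^1$-close to $F$ and bounded in $C^2$, is {\em uniform} if:
\begin{itemize}
\item[U1.] there are constants $c,C_j>0$ such that $|\nabla^jF'|\leq C_j\rho(p)^{2-j}$, $j\geq2$, on the Riemannian ball of radius $c\rho(p)$ around each non-singular $p\in\Sigma'$;
\item[U2.] each singular point $o\in\Sigma'$ is hyperbolic, and near $0$ we have $\Phi_o^{-1}(\Sigma')=\{z=u(w)\}$, where the germ $u$ belongs to a fixed finite list.
\end{itemize}
\end{definition}

If the singular points of $\Sigma$ are hyperbolic, then $F$ alone forms a uniform family. In general we have the following.

\begin{lemma}\label{lm:prepare}
There is a uniform family containing functions which are arbitrarily $C^1$-close to $F$ and equal to $F$ outside arbitrarily small neighborhoods of $\Sigma$.
\end{lemma}

\begin{proof}
After a $C^\infty$-small perturbation the singular points are non-degenerate. Near one of them, $o$, write $F\circ\Phi_o=A\cdot(z-u(w))$. The functions $A^{\pm1}$ and $u$ are bounded in $C^\infty$ independently of $o$ and of the perturbation. In particular, the $2$-jet $q_1$ of $u$ is a quadratic form of norm less than a fixed $R_0$.

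Consider the quadratic forms $q$ of norm $<R_0$ for which $\lambda_\st+dq$ vanishes only at $0$. They form an open semialgebraic set, which has finitely many components. In each component fix a form for which the Liouville field of $\lambda_\st+dq$ is hyperbolic. This is a dense condition, as one sees by scaling $q$. Let $q_s$, $s\in[0,1]$, be a smooth path in this set from one of the fixed forms to $q_1$. Put
$$u'(w):=q_{s(w)}(w)+\chi_1(w/r)\,(u-q_1)(w),\qquad s(w):=\chi_2\big(L^{-1}\log(r/|w|)\big).$$
Here $\chi_1$ vanishes near $0$ and equals $1$ outside the unit ball, while $\chi_2:\R\to[0,1]$ equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. Then $u'=q_0$ near $0$ and $u'=u$ for $|w|\geq r$.

For $|w|\leq r$, the form $du'$ differs from $(dq_s)|_{s=s(w)}$ by $O((r+L^{-1})|w|)$. So for small $r$ and large $L$ there are no new singular points. We also get $|\nabla^j(u'-u)|\leq C_j|w|^{2-j}$, $j\geq0$. The constants $C_j$ can be taken independent of the perturbation. Indeed, bounded semialgebraic families of paths allow us to choose $q_s$ of bounded length, and we may traverse it as slowly as we wish.

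Replace $F\circ\Phi_o$ by $A\cdot\big(z-u-\chi_3(z/r)(u'-u)\big)$, where $\chi_3$ is a cut-off function equal to $1$ near $0$. The new zero set is $\{z=u'\}$, so U2 holds. The change is $O(r)$ in $C^1$ and bounded in $C^2$. Thus $\rho$ is uniformly Lipschitz, and it vanishes at $o$. Consequently, if $c$ is small and the ball in U1 meets the support of the change, then both $|w|$ and $r$ are bounded below on this ball by a fixed multiple of $\rho(p)$. This gives U1.
\end{proof}

Until Section~\ref{sec:proofs}, $F$ denotes a member of a uniform family and $\Sigma$ its zero set. The words {\em bounded} and {\em uniform}, and the symbol $O(\cdot)$, refer to constants which depend neither on the member nor on $\delta$. We assume $\delta$ so small, depending on the member, that the germs in U2 describe $\Sigma$ wherever $\rho=O(\delta)$. Only finitely many derivatives of $F$, in a number depending on $n$, enter the arguments below. So it is enough to have U1, and all the $C^\infty$-bounds derived from it, up to a fixed finite order.

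\subsection{Charts}
Put $\cB:=B_{10}\times[-10,10]^2\subset\HH\times\R^2$. Subsets of $\HH\times\R$ are identified with subsets of $\{x=0\}$.

\begin{lemma}\label{lm:charts}
There are non-singular points $p_i\in\Sigma$ and contact embeddings $k_i:\cB\to M$ with $k_i(0)=p_i$ such that, with $\rho_i:=\rho(p_i)$:
\begin{itemize}
\item[(i)] the maps $\Delta_{\rho_i}^{-1}\Phi_{p_i}^{-1}k_i$ and their inverses are bounded in $C^\infty$;
\item[(ii)] $F\circ k_i=\rho_i^2u_ix$ with $u_i^{\pm1}$ bounded in $C^\infty$, and $\p_t$ directs the characteristic foliation of $\Sigma$;
\item[(iii)] on $\{x=0\}$ the function $\rho\circ k_i$ is comparable to $\rho_i$, and $k_i$ multiplies lengths by a factor comparable to $\rho_i$;
\item[(iv)] the sets $k_i(B_1\times[-1,1])$ cover $\{\rho>0\}$, and each chart meets a bounded number of others;
\item[(v)] if two charts meet, their transition map extends to $\cB$ with bounded derivatives. On $\{x=0\}$ it has the form $(v,t)\mapsto(G(v),t'(v,t))$, where $G$ is a contact embedding.
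\end{itemize}
\end{lemma}

\begin{proof}
For a non-singular $p$ put $F_p:=\rho(p)^{-2}F\circ\Phi_p\circ\Delta_{\rho(p)}$. By U1 these functions are bounded in $C^\infty$ on a uniform neighborhood of $0$, and $d_0F_p|_{\Ker\alpha_\st}$ is bounded away from zero.

Near a non-singular point, any hypersurface is contactomorphic to $\{x=0\}\subset\HH\times\R^2$. To see this, take a flow-box and Darboux coordinates on its transversal, and use the fact that the induced form determines the contact germ \cite[Proposition 3.2]{EP}. These steps consist of solving ordinary differential equations. So for the hypersurfaces $\{F_p=0\}$ they give charts of uniform size with uniform bounds. Restrict them to a much smaller uniform neighborhood of $0$, and identify it with $\cB$ by a fixed dilation. Composing with $\Phi_p\Delta_{\rho(p)}$ gives charts satisfying (i) and (ii).

Property (iii) holds because $\rho$ is Lipschitz and $|\alpha(Y)|\leq\rho|Y|$ on $T\Sigma$. For (v), note that if $\Psi$ ranges over a $C^\infty$-bounded set of contact embeddings fixing $0$, then
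\begin{equation}\label{eq:rescale}
\Delta_r^{-1}\Psi\Delta_r,\quad 0<r\leq1,\quad\text{are bounded in }C^\infty,
\end{equation}
since the $z$-component of $\Psi$ has no term linear in $w$. The stated form of the transition map expresses that it preserves the characteristic foliation. Finally, take for $\{p_i\}$ a maximal $c'$-separated set for the metric of $\Sigma$ multiplied by $\rho^{-2}$, with $c'$ small and uniform. Then (iv) follows from (iii).
\end{proof}

\subsection{Cells}
Put $\delta_i:=\delta/\rho_i$, and call the chart $k_i$ {\em active} if $\delta_i\leq\delta_*$. There are finitely many active charts. The uniform constants below are chosen in the following order: $N$, then $\eta$ and $\sigma$, then the plug $\pi_\tau$, and then $\delta_*\ll\eta$.

For each active chart choose a maximal $\delta_i/2$-separated set $A_i\subset B_2$. The sets $k_i(B_{4\delta_i}(v)\times[-4,4])$, $v\in A_i$, will be called {\em tubes}. The maps $G$ in (v) are locally bi-Lipschitz for $d$, with uniform constants. So each tube meets at most $N$ tubes, where $N$ is uniform.

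In each tube we choose two {\em cells}
$$Q_m=k_i\big(B_{3\delta_i}(v)\times[t_m,t_m+\eta]\big),$$
a lower one with $t_m\in[-3,-2]$ and an upper one with $t_m\in[2,3]$. We require that all the enlarged cells $k_i(B_{4\delta_i}(v)\times[t_m-\eta,t_m+2\eta])$ be disjoint. This can be arranged one cell at a time if $\eta$ is small: at most $2N$ earlier cells interfere, and each excludes an interval of values of $t_m$ of length $O(\eta)$.

For a small uniform $c_1$, the thickened cells $\wh Q_m\subset M$, given by $|x|\leq c_1\delta_i$ over $Q_m$, are also disjoint. Indeed, if two of them met, the two cells would be joined by a curve tangent to $\xi$ of length $O(c_1\delta_i)$ in the chart $k_i$. Such a curve, starting in $Q_m$ and ending on $\Sigma$, ends in the enlarged cell.

The contact map
$$j_m(v',t,x):=k_i\big(v\cdot\Delta_{\delta_i}v',\ t_m+\eta t,\ \delta_i^2x/\eta\big)$$
sends $B_3\times[0,1]$ onto $Q_m$. Given a collection $\om=(\om_m)$ of points of $B_{1/4}$, translate the plug $\pi_\tau$ by $\om_m$ on the left, and install it in $Q_m$ by means of $j_m$. For small $\delta_*$ it lies in $\{|x|<c_1\delta_i/2\}$. So we obtain embedded hypersurfaces $\Sigma_{\tau,\om}$, parametrized by $\Sigma$.

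On $Q_m$ the form $\alpha|_\Sigma$ is a positive function times $(j_m)_*\alpha_\st$. Keep this function, and replace $\alpha_\st$ by the form induced on the translated plug. This defines a form $\beta_{\tau,\om}$ on $\Sigma$, which is a positive multiple of $\alpha|_{\Sigma_{\tau,\om}}$. We denote its characteristic field by $X_{\tau,\om}$.

\subsection{Cores and windows}
We cover $\Sigma$ by compact {\em cores} $K$, each lying in a compact {\em window} $O_K$. For an active chart and $v\in A_i\cap B_{3/2}$ we take the {\em regular} core and window
$$K=k_i\big(B_{\delta_i/2}(v)\times[-1,1]\big),\qquad O_K=k_i\big(B_{C_1\delta_i}(v)\times[-4,4]\big),$$
where $C_1$ is large and independent of $\delta_*$. A point not covered by these cores has $\rho=O(\delta/\delta_*)$. For each singular point $o$ we take, in the chart $\Phi_o$, the {\em singular} core $\{|w|\leq C_2\delta\}\subset\Sigma$ and the window $\{|w|\leq C_3\delta\}\subset\Sigma$. Here $C_2$ is so large that the regular cores cover the complement of the interiors of the singular ones. The constant $C_3$ is so large that the interior of this window contains the windows of all regular cores which meet the singular core.

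Each window meets a bounded number of cells, and each cell meets a bounded number of windows.

\begin{lemma}\label{lm:stop}
Let $\tau\leq0$ and let $\om$ be arbitrary. A path of $X_{\tau,\om}$ which meets a core $K$ stays in $\Int O_K$ and never returns to a cell which it has left. Every trajectory converges to zeroes in both directions. If $\tau<0$, there are no closed broken trajectories.
\end{lemma}

\begin{proof}
Call a function {\em monotone} if it strictly increases along non-constant trajectories outside the cells, and its minimum on the exit face of each cell exceeds its maximum on the entrance face. The coordinate $t$ is monotone on an active chart, because it varies by $O(\delta_*)\ll\eta$ on each face. Near a singular point there is a quadratic form $\ell(w)$ whose derivative along the original characteristic field is at least $c|w|^2$. In a nearby chart, $\rho_i^{-2}\ell\circ k_i$ has bounded differential, and its $t$-derivative is bounded below by a positive constant. So $\ell$ is monotone too. Hence, within a window, a path never returns to a cell.

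Let $K$ be regular, and follow a path forward from a point of $K$. If it starts in a cell, it either remains there or leaves it. So we may assume that it starts outside the interiors of the cells, at a point $k_i(v',t')$ with $d(v,v')=O(\delta_i)$ and $|t'|<\frac32$. Choose $v''\in A_i$ with $d(v',v'')\leq\delta_i/2$.

The $\HH$-coordinate of the path is constant outside the cells. By P3, crossing a cell changes it by at most $C_0\sigma\delta_i$, where $C_0$ is uniform. At most $2N$ cells meet the tube of $v''$, and we choose $\sigma$ so that $2NC_0\sigma<\frac14$. Then, whenever the path is outside the cells, its $\HH$-coordinate lies in $B_{3\delta_i/4}(v'')$.

Let $Q_m$ be the upper cell of this tube. The path cannot bypass $Q_m$ inside another cell, because the enlarged cells are disjoint and $t$ is almost constant on the faces. If it enters $Q_m$, it does so through $j_m(B_{3/4}\times0)\subset j_m(\om_mB_1\times0)$, and by P3 it never leaves. Thus the path stays in $\Int O_K$. In backward time we use the lower cell in the same way.

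A path which leaves a singular core passes through a regular core meeting it, and so it stays in the singular window.

It follows that each half-trajectory eventually either stays in one cell or avoids all cells. In the first case it converges to a zero by P2. In the second case the monotone function forces it to converge to a singular point of $\Sigma$. Likewise, a closed broken trajectory would have to lie in one cell, which P2 excludes.
\end{proof}

\section{From plugs to convex graphs}

For generic $\om$ the hypersurface $\Sigma_{0,\om}$ will turn out to be convex, and hence so will $\Sigma_{\tau,\om}$ for small $\tau>0$. The derivatives of $H_\tau$ blow up as $\tau\to0$, so we need a range of $\tau$ which does not shrink with $\delta$.

\subsection{Uniform general position}
We use the local lemma in the following form, see \cite{EL} and \cite[Corollary 5.1.2]{AS}. Suppose that each of finitely many events has probability at most $p$, and is independent of the collection of all the other events except at most $q$ of them. If $ep(q+1)\leq1$, then with positive probability none of the events occurs.

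\begin{prop}\label{prop:uniform}
There is a uniform $\tau_0>0$ with the following property. For every member of the family and every sufficiently small $\delta$, one can choose $\om$ so that $\Sigma_{\tau,\om}$ is convex for all $|\tau|\leq\tau_0$, and Weinstein convex for $-\tau_0\leq\tau<0$.
\end{prop}

\begin{proof}
Call a core $K$ {\em good} for $(\tau,\om)$ if for every $p\in K$ there is a time $t$ such that $J(t,p)>2$ and the arc from $p$ to $X_{\tau,\om}^t(p)$ lies in $\Int O_K$. Here $J$ is computed for $\beta_{\tau,\om}$. Since $K$ is compact, this property persists under $C^2$-small changes of the form. It is also unaffected by multiplying the form by a positive constant.

If all cores are good, then $\Sigma_{\tau,\om}$ is convex by Lemma~\ref{lm:criterion}. If moreover $\tau<0$, it is Weinstein convex by P2 and Lemmas~\ref{lm:Weinstein} and~\ref{lm:stop}.

Let the $\om_m$ be independent and uniformly distributed in $B_{1/4}$. Let $\mathcal E_K$ be the event that $K$ fails to be good for some $|\tau|\leq\tau_0$. It is closed, and it involves only the cells which meet $O_K$. So the number $q$ in the local lemma is bounded. It therefore suffices to prove that the probability of $\mathcal E_K$ tends to $0$ with $\tau_0$, uniformly in the member, in $\delta$ and in $K$. Suppose that this fails along a sequence.

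\smallskip\noindent{\sl Passing to a limit.} Near a regular window use the coordinates $(v',t)\mapsto k_i(v\cdot\Delta_{\delta_i}v',t)$, and near a singular one use $w/\delta$. The core and the window then become fixed sets. The form $\delta^{-2}\alpha|_\Sigma$ becomes $u\alpha_\st$, with $u^{\pm1}$ bounded in $C^\infty$, in the first case. In the second case it becomes $\lambda_\st+d(\delta^{-2}u(\delta w))$, with $u$ from the list in U2.

In these coordinates, the parametrizations $j_m$ of the cells meeting the window are bounded in $C^\infty$ together with their inverses. This follows from Lemma~\ref{lm:charts} and \eqref{eq:rescale}; in the singular case $\delta_i$ is bounded below. Pass to a subsequence along which the type of the core and the number of these cells are constant, and all these data converge.

The limit is again a window with finitely many disjoint cells, and it defines limit forms $\beta_{\tau,\om}$. The inequalities used in the proof of Lemma~\ref{lm:stop} hold with uniform margins, so that lemma applies to the limit.

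\smallskip\noindent{\sl The limit core is good for $(0,\om)$, for almost all $\om$.} A trajectory through $p\in K$ stays in $\Int O_K$ and converges to zeroes in both directions. If it ends at a negative zero or starts at a positive one, then $J(\cdot,p)$ is unbounded. This includes constant trajectories. So we only have to exclude retrograde connections through $K$.

A window contains at most one zero outside the cells. Hence one end of such a connection lies in a cell $Q_m$. Suppose that it is the negative end, the other case being symmetric. By P2 and P4 the connection leaves $Q_m$ through $j_m(\om_m\Lambda_-\times1)$, and it never returns.

Fix all $\om_{m'}$ with $m'\neq m$. Let $Y\subset B_3$ consist of the points $v$ such that the forward trajectory of $j_m(v,1)$ converges to a positive zero within the window, without returning to $Q_m$. This set does not depend on $\om_m$. Each such trajectory meets either one of the sets $j_{m'}(\om_{m'}\Lambda_+\times0)$ or the local stable manifold of a positive singular point. So these trajectories fill a set of dimension $\leq n$, and its transverse section $Y$ has dimension $\leq n-1$.

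The connection can exist only if $\om_m\in Y\cdot\Lambda_-^{-1}$. This set is the image under a smooth map of a set of dimension $\leq2n-2$. Since $\dim\HH=2n-1$, it has measure zero. The claim follows by Fubini's theorem.

\smallskip
Goodness is an open property, and $\tau_0\to0$ along our sequence. Hence almost every $\om$ belongs to only finitely many of the events $\mathcal E_K$ in the sequence. By dominated convergence their probabilities tend to $0$, a contradiction.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the singular points of $\Sigma$ are hyperbolic, we use the family consisting of $F$ alone. Otherwise we first replace $F$ by a member of the family of Lemma~\ref{lm:prepare}. This change is small in $C^1$ and bounded in $C^2$, and it moves $\Sigma$ by a $C^1$-small isotopy. So it is enough to prove the theorem for the members of a uniform family, with a uniform constant $C$.

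Take $\tau_0$ and $\om$ from Proposition~\ref{prop:uniform}, and put $\wt\Sigma:=\Sigma_{\tau_0,\om}$. The plugs preserve the coordinate $t$, and the cells have width $O(\delta)$. So the isotopy $\Sigma_{\tau,\om}$, $|\tau|\leq\tau_0$, is $O(\delta)$-small. This gives b).

By P1, in the chart $k_i$ the set $\wt\Sigma\cap\wh Q_m$ is the graph of
$$H_m:=\eta^{-1}\delta_i^2\,H_{\tau_0}\big(\om_m^{-1}v',\,(t-t_m)/\eta\big).$$
Here $v'$ is the rescaled coordinate, in which a point of $\HH$ is written as $v\cdot\Delta_{\delta_i}v'$. Let $\chi$ be a cut-off function with values in $[0,1]$, supported in $(-c_1,c_1)$ and equal to $1$ on $[-c_1/2,c_1/2]$. Define
$$\wt F\circ k_i:=\rho_i^2u_i\cdot\big(x-\chi(x/\delta_i)H_m\big)\quad\text{on }\wh Q_m,$$
and $\wt F:=F$ elsewhere. Since $|H_m|<c_1\delta_i/2$, the zero set of $\wt F$ is $\wt\Sigma$, and it is a regular level.

Use the coordinates $(v',t,x')$ on $\wh Q_m$, where $x'=x/\delta_i$. As $\rho_i\delta_i=\delta$ and $\tau_0$ is uniform, the function $\delta^{-2}(\wt F-F)$ has bounded derivatives in these coordinates. By Lemma~\ref{lm:charts}(i), each field $\rho_iY_l$ is a combination, with $C^\infty$-bounded coefficients, of
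$$E_j,\quad E'_j,\quad \p_x,\quad \p_t+x\p_z.$$
Multiplied by $\delta_i$ and written in the new coordinates, these fields become $E_j$, $E_j'$, $\p_{x'}$ and $\delta_i\p_t+x'\p_{z'}$. So the fields $\delta Y_l$ also have bounded derivatives. We conclude that
$$|Y_{l_1}\cdots Y_{l_j}(\wt F-F)|\leq C\delta^{2-j},\qquad j=0,1,2,$$
which gives a).

Finally, let $e_s$ be given on $Q_m$, in the chart $k_i$, by $(v,t,0)\mapsto(v,t,sH_m)$, and let it be the inclusion elsewhere. It is $O(\delta)$-small. The differential of $H_m$ in the chart is bounded. By Lemma~\ref{lm:charts}, $|dk_i|=O(\rho_i)$ and $|dk_i^{-1}|_{T\Sigma}|=O(1/\rho_i)$. This proves c). The cells avoid the singular points of $\Sigma$, and graphs have no singular points. This proves d).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
By McDuff \cite{McD} for $n=2$, and Massot, Niederkr\"uger and Wendl \cite{MNW} in general, there is a connected $2n$-dimensional Liouville domain $(W,\lambda)$ with two boundary components $N_1,N_2$.

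We may assume that the Liouville field is radial on a small Darboux ball, and has trajectories going from this ball to both $N_1$ and $N_2$. Indeed, join the ball to $N_1$ and $N_2$ by disjoint arcs, which are radial near the ball and are trajectories near $\p W$. Replace $\lambda$ by $\lambda+dk$, where $k$ is locally constant near $\p W$ and $dk$ is suitably prescribed on the ball and along the arcs. There is no period obstruction, because $N_1\neq N_2$.

Let $W_0$ be the complement of the open ball, and $S$ its boundary sphere. Choose non-empty connected open sets $U_i\subset S$ of points flowing to $N_i$. Choose also a contactomorphism $\psi$ of $S$, isotopic to the identity, with $\psi(U_i)\cap U_j\neq\varnothing$ for all $i,j$. Form the closed manifold
$$\Sigma:=W\cup_{\p W}\ol W_0\cup_\psi W_0\cup_{\p W}\ol W,$$
where the bar reverses the orientation. After multiplication by positive functions in collars of the seams, the Liouville forms glue to a form $\beta$. Its field $X$ crosses the collars from left to right. Outside the collars, $g>0$ on $W,W_0$ and $g<0$ on $\ol W,\ol W_0$. Let $\theta$ be the $1$-form dual to $X$ for some metric. The form $\alpha=\beta+d(gx)+x\theta$ on $\Sigma\times\R$ restricts to $\beta$ on $\Sigma\times0$. It is contact nearby, since along $\Sigma\times0$
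$$\alpha\wedge(d\alpha)^n=(g^2+|X|^2)\,dx\wedge\Omega .$$

As $S$ is simply connected, there is a map of a square to $S\subset W_0$ which sends the vertical sides into $U_1$ and $U_2$, and the horizontal sides into $\psi(U_1)$ and $\psi(U_2)$.

For a hypersurface $C^1$-close to $\Sigma$, the corresponding $X'$ and $g'$ are $C^0$-close to $X$ and $g$. Let $G_i^+$ be the set of points of the square whose forward $X'$-trajectory leaves $W_0$ through $N_i$. Let $G_i^-$ be the set of those whose backward trajectory leaves $\ol W_0$ through $N_i$. For each sign, $G_1^\pm$ and $G_2^\pm$ are disjoint open sets containing opposite sides of the square. By the Poincar\'e--Miranda theorem, the two functions
$$\dist(\cdot,(G_1^\pm)^c)-\dist(\cdot,(G_2^\pm)^c)$$
have a common zero. This point lies in none of the four sets.

Its trajectory therefore remains in $W_0$ for all positive times and in $\ol W_0$ for all negative times, and it eventually avoids the collars in both directions. So $J\to0$ as $t\to\pm\infty$, and the hypersurface is not convex by Lemma~\ref{lm:criterion}.
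\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. Spencer, {\em The Probabilistic Method}, 2nd ed., Wiley, 2000.

\bibitem{Ch} J. Chaidez, Robustly non-convex hypersurfaces in contact manifolds, arXiv:2406.05979.

\bibitem{CE} K. Cieliebak and Y. Eliashberg, {\em From Stein to Weinstein and Back}, AMS Colloquium Publications, {\bf 59} (2012).

\bibitem{Do} S. K. Donaldson, Symplectic submanifolds and almost-complex geometry, {\em J. Differential Geom.}, {\bf 44} (1996), 666--705.

\bibitem{EP} Y. Eliashberg and D. Pancholi, Honda-Huang's work on contact convexity revisited, arXiv:2207.07185.

\bibitem{EL} P. Erd\H os and L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in {\em Infinite and Finite Sets}, North-Holland, 1975, 609--627.

\bibitem{FS} G. B. Folland and E. M. Stein, Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group, {\em Comm. Pure Appl. Math.}, {\bf 27} (1974), 429--522.

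\bibitem{Gi} E. Giroux, Convexit\'e en topologie de contact, {\em Comment. Math. Helv.}, {\bf 66} (1991), 637--677.

\bibitem{Gi02} E. Giroux, G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures, {\em Proc. ICM (Beijing, 2002)}, Vol. II, 405--414.

\bibitem{HH} K. Honda and Y. Huang, Convex hypersurface theory in contact topology, arXiv:1907.06025; the current version is joint with J. Breen and A. Christian.

\bibitem{Le} J. Lewowicz, Lyapunov functions and topological stability, {\em J. Differential Equations}, {\bf 38} (1980), 192--209.

\bibitem{MNW} P. Massot, K. Niederkr\"uger and C. Wendl, Weak and strong fillability of higher dimensional contact manifolds, {\em Invent. Math.}, {\bf 192} (2013), 287--373.

\bibitem{McD} D. McDuff, Symplectic manifolds with contact type boundaries, {\em Invent. Math.}, {\bf 103} (1991), 651--671.

\bibitem{SS} M. Shub and D. Sullivan, Homology theory and dynamical systems, {\em Topology}, {\bf 14} (1975), 109--132.

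\bibitem{Wi} F. W. Wilson, Jr., On the minimal sets of non-singular vector fields, {\em Ann. of Math.}, {\bf 84} (1966), 529--536.

\end{thebibliography}

\end{document}
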